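\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Shortest curves in the Brownian trace:\\ Loop erasure is not optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any two points of a planar Brownian path are joined, inside the path, by an arc of Hausdorff dimension at most $5/4-\eps$, for some constant $\eps>0$. Hence Burdzy's percolation dimension of the Brownian trace is strictly smaller than the dimension of $SLE_2$. The same holds in three dimensions, with $5/4$ replaced by the growth exponent of loop-erased random walk. In both dimensions, we deduce that graph distances in the range of simple random walk are smaller than the length of its loop erasure by a power of the number of steps. The proof uses rare, nearly straight loops of the Brownian loop soup as shortcuts at every scale.
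\end{abstract}

\section{Introduction}

The Brownian intersection exponents, whose planar values were found by Lawler, Schramm and Werner (see \cite{LSW3,LSWf}), give the dimensions of several subsets of a Brownian path. This paper concerns a neighbouring question which they leave open: how small can the dimension of a curve contained in the path be?

Let $B$ be a Brownian motion in $\R^d$, where $d\in\{2,3\}$. Following Burdzy \cite{Bu}, the \emph{percolation dimension} of $B[0,1]$ is the infimum of the Hausdorff dimensions of the nondegenerate arcs that it contains. Burdzy asked whether it equals $1$ when $d=2$.

The exponents give information in both directions. The outer boundary of the planar path has dimension $4/3$ \cite{LSWf}, so the percolation dimension is at most $4/3$. On the other hand, a curve in $B[0,1]$ from $B_0$ to $B_1$ passes through all the cut points. These form a set of dimension $2-\xi_d(1,1)$, where $\xi_d(1,1)$ is the intersection exponent of two paths \cite{Lcut}. This number is $3/4$ in the plane and exceeds $1$ in space.

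The best upper bounds so far come from loop erasure. Let $\beta_d$ be the growth exponent of loop-erased random walk, so that the loop erasure of a walk run to distance $R$ has about $R^{\beta_d}$ steps. Then $\beta_2=5/4$ \cite{Ke}, while $\beta_3$ exists \cite{Sh18} and lies in $[3/2,5/3]$ \cite{Ca,L99}. The Brownian trace contains a copy of the scaling limit of loop-erased walk, which is an arc of dimension $\beta_d$. This is due to Zhan \cite{Zh} for $d=2$, and to Sapozhnikov and Shiraishi \cite{SS} for $d=3$.

Recently, Shiraishi \cite{Sh26} showed for $d=3$ that the least dimension of a curve from $B_0$ to $B_1$ in the trace is twice a graph distance exponent, and that this exponent is at most $\beta_3/2$. B\"aumler and Hutchcroft \cite{BH} study such exponents in a general setting. As far as we know, it was not known in either dimension whether any curve does better than the loop erasure.

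We prove the following results.

\begin{theorem}\label{tBM}
Let $d\in\{2,3\}$. There is a constant $\eps>0$ such that almost surely, for all $0\le s<t$ with $B_s\ne B_t$, the set $B[s,t]$ contains an arc from $B_s$ to $B_t$ of Hausdorff dimension at most $\beta_d-\eps$. In particular, the percolation dimension of planar Brownian motion is strictly less than $5/4$.
\end{theorem}

\begin{theorem}\label{tRW}
Let $d\in\{2,3\}$, and let $\mathcal G_n$ be the graph formed by the edges that a simple random walk on $\Z^d$ traverses in its first $n$ steps. There are constants $\eps>0$ and $C$ such that the diameter of $\mathcal G_n$ in its graph metric satisfies
$$
\E\bigl[\diam \mathcal G_n\bigr]\le C\,n^{\beta_d/2-\eps},\qquad n\ge1 .
$$
\end{theorem}

These theorems do not settle Burdzy's question. The $\eps$ given by the proof is very small, whereas simulations in the plane point to a dimension equal or close to $1$ \cite{ZDH}.

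The closest earlier result is the theorem of Damron, Hanson and Sosoe \cite{DHS} that shortest crossings in critical planar percolation are polynomially shorter than lowest crossings. We share with it the plan of improving a distinguished curve by shortcuts at many scales. There, the shortcuts are controlled through arm events and planar topology. Here, they come from a Poisson process that is independent of the curve.

In outline, the proof goes as follows. Measure the cost of a connection by its $\alpha$-dimensional Hausdorff content, and let $m$ be the mean cost of travelling within a Brownian path of unit duration. By \cite{SS}, the trace consists of the loop-erased curve together with the loops of an independent loop soup that meet it. In a cube of side $r$ there is, with a small probability $p$, a loop that runs almost straight from an early part of the curve to a late part and back. It consists of about $2K$ Brownian pieces of size $r/K$, so its mean cost is of order $K^{1-\alpha}r^\alpha m$. We use such loops at every scale.

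A deterministic counting lemma shows that the part of the curve which is never bypassed has dimension at most $\beta_d-cp$. For $\alpha$ slightly below $\beta_d$, this part costs nothing, and the loops cost $O(K^{1-\alpha}m)$ in total. The point is that $p$ cancels from this last estimate. Taking $K$ large then forces $m=0$.

\section{Notations and terminology}

Fix $d\in\{2,3\}$, and put
$$
\beta:=\beta_d,\qquad a:=(1+\beta)/2,
$$
so that $1<a<\beta<2$. The parameter $\alpha$ ranges over $[a,\beta]$. In Sections \ref{smom}--\ref{sshort}, the positive constants $c,C$ depend neither on $\alpha$ nor on the integer $K$ introduced in Section \ref{sloops}. The open unit ball is $\U$. The Brownian motion $B$ starts at $0$, and $\tau$ is its exit time from $\U$.

Dyadic cubes are half-open. The side of a cube $Q$ is $r(Q)$, and $Q$ has generation $k$ if $r(Q)=2^{-k}$. We use two Hausdorff contents:
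$$
\cH^\alpha(E):=\inf\sum_i(\diam U_i)^\alpha,\qquad M(E):=\inf\sum_i r(Q_i)^a .
$$
The first infimum is over all countable covers of $E$, and the second is over covers by dyadic cubes. Both contents are countably subadditive, and $M$ is comparable to $\cH^a$.

A \emph{continuum} is a nonempty compact connected set. For points $x,y$ of a continuum $A$, let
$$
h_A(x,y):=\inf\bigl\{\cH^\alpha(\Gamma):\ \Gamma\subset A\text{ is a continuum containing }x\text{ and }y\bigr\}.
$$
This decreases as $A$ grows, and $h_{A\cup A'}(x,z)\le h_A(x,y)+h_{A'}(y,z)$. For a continuous path $\omega$ and a compact time interval $I$, define the \emph{cost}
$$
\Delta(\omega;I):=\sup_{[s,t]\subset I}h_{\omega[s,t]}(\omega_s,\omega_t).
$$
We omit $I$ when it is the whole lifetime of $\omega$, and write $\Delta[s,t]$ for $\Delta(B;[s,t])$. The cost is monotone in $I$, subadditive over adjacent intervals, and invariant under time reversal. It is at most $(\diam\omega(I))^\alpha$, and is multiplied by $\lambda^\alpha$ when space is scaled by $\lambda$. Set
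$$
m=m(\alpha):=\E\,\Delta[0,1]<\infty .
$$

These quantities are measurable. Indeed, the content of a compact set can be computed with finite covers taken from a fixed countable family of closed sets. For a closed set $V$, the condition that $A\cap V$ contain a continuum through $x$ and $y$ is closed in $(A,x,y)$. Finally, the supremum defining $\Delta$ may be restricted to rational times.

Let $\mu$ be the rooted Brownian loop measure
$$
\mu=\int_{\R^d}dx\int_0^\infty\frac{dt}{t}\,(2\pi t)^{-d/2}\,\P^t_{x,x},
$$
where $\P^t_{x,x}$ is the law of the Brownian bridge of duration $t$ from $x$ to $x$. It is invariant under translations and Brownian scaling. The \emph{loop soup} $\cL$ is a Poisson process with intensity $\mu$ \cite{LW}.

Let $\eta$ be the scaling limit of loop-erased random walk from $0$ to $\partial\U$, taken independent of $\cL$. It is almost surely an arc from $0$ to $\partial\U$. For $d=2$ it is radial $SLE_2$ \cite{LSWl}; for $d=3$, see \cite{Ko,SS}. We need two further facts about it.

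\begin{itemize}
\item[(F1)] The union of $\eta$ and of the loops of $\cL$ that lie in $\U$ and meet $\eta$ has the same law as the compact set $B[0,\tau]$ \cite[Theorem 1.1]{SS}.
\item[(F2)] For each $\sigma\in(0,1/2)$ there is a constant $C_\sigma$ such that
$$\P[\dist(x,\eta)\le r]\le C_\sigma r^{d-\beta}$$
whenever $\sigma\le|x|\le1-\sigma$ and $r>0$. See \cite{MZ} for $d=2$ and \cite[Theorem 1.4]{HLS} for $d=3$.
\end{itemize}

\section{Moments of the cost}\label{smom}

In this section we bound $m$ by the mean cost of crossing a fixed spherical shell. We begin with a standard consequence of subadditivity.

\begin{lemma}\label{lL2}
We have $\E\bigl[\Delta[0,1]^2\bigr]\le2m^2$ and $\E\bigl[\Delta[0,\tau]^2\bigr]\le Cm^2$.
\end{lemma}

\begin{proof}
The process $t\mapsto\Delta[0,t]$ is continuous and nondecreasing. Apply the strong Markov property when it first reaches $x>0$. By subadditivity, for $y>0$,
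$$
\P\bigl[\Delta[0,1]\ge x+y\bigr]\le\P\bigl[\Delta[0,1]\ge x\bigr]\,\P\bigl[\Delta[0,1]\ge y\bigr].
$$
Integration over $x$ and $y$ gives the first claim. Next,
$$\Delta[0,\tau]\le\sum_{k\ge0}1_{\{\tau>k\}}\,\Delta[k,k+1].$$
The $k$-th term has $L^2$ norm at most $\sqrt2\,m\,\P[\tau>k]^{1/2}$, and $\tau$ has an exponential tail.
\end{proof}

For $\sigma\in(0,1/2)$, let $Y_\sigma$ be the infimum of $\cH^\alpha(\Gamma)$ over all continua $\Gamma\subset B[0,\tau]$ that meet both $\{|x|\le\sigma\}$ and $\{|x|\ge1-\sigma\}$. It depends only on the set $B[0,\tau]$, so it can be studied by means of (F1).

\begin{lemma}\label{lshell}
There is a $\sigma\in(0,1/2)$, not depending on $\alpha$, such that $m\le C\,\E Y_\sigma$.
\end{lemma}

\begin{proof}
We first compare $m$ with the mean of $Y:=h_{B[0,\tau]}(0,B_\tau)$. Let $\rho\in(0,1)$ and $\tau_0:=0$. Let $\tau_i$ be the first time after $\tau_{i-1}$ at which $B$ is at distance $\rho$ from $B_{\tau_{i-1}}$, and let $N$ be the first $i$ with $\tau_i\ge1$. Then $\E N\le C\rho^{-2}$.

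A subinterval of $[0,1]$ is a union of some of the intervals $[\tau_{i-1},\tau_i]$, $i\le N$, and of parts of at most two others. Hence
$$
\Delta[0,1]\le\sum_{i\le N}h_{B[\tau_{i-1},\tau_i]}(B_{\tau_{i-1}},B_{\tau_i})
+2\Bigl(\sum_{i\le N}\Delta[\tau_{i-1},\tau_i]^2\Bigr)^{1/2}.
$$
Wald's identity, scaling and Lemma \ref{lL2} give
$$
m\le C\rho^{-2}\,\E Y+C\rho^{a-1}m .
$$
Since $a>1$, we may fix $\rho$ so that the last term is at most $m/2$. Thus $m\le C_1\E Y$ for a constant $C_1$.

Now let $T$ be the last time before $\tau$ at which $|B|\le\sigma$, and let $T'$ be the first time at which $|B|=1-\sigma$. Then
$$
Y\le Y_\sigma+\Delta[0,T]+\Delta[T',\tau].
$$
Let $u\in(0,1)$. Scaling, the strong Markov property at $T'$, the Cauchy--Schwarz inequality and Lemma \ref{lL2} show that
$$
\E\,\Delta[0,T]+\E\,\Delta[T',\tau]
\le\Bigl(2u^{1/2}+C\,\P[T>u]^{1/2}+C\,\P[\tau-T'>u]^{1/2}\Bigr)m .
$$
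Both $T$ and $\tau-T'$ tend to $0$ almost surely as $\sigma\to0$. Choosing first $u$ and then $\sigma$, we can make the right side at most $m/(2C_1)$.
\end{proof}

This value of $\sigma$ is fixed from now on.

\section{Cheap loops}\label{sloops}

We next construct loops of small cost that join two prescribed sets. For an integer $K$ and a dyadic cube $Q$, let $\Omega_Q$ be the set of loops that are rooted in $Q$ and have duration
$$(2K+2)\,u\,\bigl(r(Q)/K\bigr)^2\qquad\text{for some }u\in[1,2].$$
For fixed $K$, the sets $\Omega_Q$ are pairwise disjoint: cubes of the same generation are distinguished by the root, and different generations by the duration.

\begin{lemma}\label{lloop}
For every sufficiently large integer $K$ there is a $p=p(K)\in(0,1/2]$ with the following property. Let $Q$ be a dyadic cube of side $r$, and let $E^-,E^+\subset Q$ satisfy $M(E^\pm)\ge r^a/12$. Then there is a set $G\subset\Omega_Q$ such that:
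\begin{itemize}
\item[(i)] every loop in $G$ stays within distance $r$ of $Q$ and meets the closures of both $E^-$ and $E^+$;
\item[(ii)] $\mu(G)<\infty$ and $1-e^{-\mu(G)}\ge p$;
\item[(iii)] for every $\alpha\in[a,\beta]$,
$$
\frac1{\mu(G)}\int_G\Delta(\ell)\,d\mu(\ell)\le C\,K^{1-\alpha}\,r^\alpha\,m(\alpha).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $Q$ has side $K$, and divide it into $K^d$ unit cells. By subadditivity, there are cells $V^\pm$ with
$$\cH^a(E^\pm\cap V^\pm)\ge cK^{a-d}\ge cK^{-2}.$$

We claim that a Brownian bridge $\omega$ of duration $u\in[1,2]$ between any two points of $V^\pm$ satisfies
\begin{equation}\label{ehit}
\P\bigl[\omega\text{ meets }\overline{E^\pm}\,\bigr]\ge cK^{-2}.
\end{equation}
Frostman's lemma provides a measure $\nu$ on the closure of $E^\pm\cap V^\pm$ that has total mass $|\nu|\ge cK^{-2}$ and gives mass at most $t^a$ to each ball of radius $t$. Since $a>1$, we have $\int|x-y|^{-1}d\nu(y)\le C$ for all $x$. For $\delta\in(0,1)$, put
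$$
f(x):=\delta^{-d}\,\nu\{y:|y-x|\le\delta\},\qquad Z:=\int_{u/3}^{2u/3}f(\omega_t)\,dt .
$$
For $t\in[u/3,2u/3]$, the density of $\omega_t$ is bounded below on the unit neighbourhood of the cell. Therefore $\E Z\ge c|\nu|$. The law of $\omega$ up to time $2u/3$ has bounded density with respect to Wiener measure. Moreover, the heat kernel integrated over times in $[0,2]$ is at most $C|x-y|^{-1}$. Consequently,
$$
\E Z^2\le C\iint\frac{f(x)f(y)}{|x-y|}\,dx\,dy\le C|\nu| .
$$
Thus $\P[Z>0]\ge c|\nu|$, and letting $\delta\to0$ proves \eqref{ehit}.

Put $n:=2K+2$. Choose cells $V_0,\dots,V_n$ of $Q$ such that the closures of consecutive cells intersect and
$$
V_0=V_1=V_n=V^-,\qquad V_{K+1}=V_{K+2}=V^+ .
$$
Consider the loops $\ell$ of duration $nu$, with $u\in[1,2]$, such that $\ell(iu)\in V_i$ for all $i$. Their $\mu$-measure is finite, and is bounded below by a positive number depending only on $K$. Given $u$ and the points $\ell(iu)$, the $n$ pieces $\ell[(i-1)u,iu]$ are independent Brownian bridges.

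Let $G$ consist of those loops for which, in addition, each piece stays within distance $K$ of its starting point, the first piece meets $\overline{E^-}$, and piece number $K+2$ meets $\overline{E^+}$. Each of the bridges travels distance $K$ with probability at most $Ce^{-cK^2}$. So, for large $K$, the condition imposed on each of the two special pieces has probability at least $cK^{-2}$, and the condition on each other piece has probability at least $1/2$. This proves (i) and (ii).

The endpoints of each piece $\omega$ are at bounded distance from each other. Hence its first half, and the reversal of its second half, have bounded densities with respect to Wiener measure. Lemma \ref{lL2} gives $\E[\Delta(\omega)^2]\le Cm^2$. By the Cauchy--Schwarz inequality, the mean of $\Delta(\omega)$ given an event of probability $q$ is at most $Cq^{-1/2}m$. Summing over the pieces, the mean of $\Delta(\ell)$ on $G$ is at most $C(n+K)m\le CKm$. Scaling back by $r/K$ gives (iii).
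\end{proof}

\section{The shortcut argument}\label{sshort}

A shortcut in a cube $Q$ will bypass all of the curve in $Q$, except for two small parts to which the shortcut is attached. The following deterministic lemma shows that few cubes can owe their survival to these parts at almost every scale.

\begin{lemma}\label{lcount}
Let $Q_0$ be a dyadic cube. Suppose that each dyadic cube $Q\subset Q_0$ is assigned a set $E_Q\subset Q$ with $M(E_Q)\le r(Q)^a/6$. For dyadic cubes $R\subsetneq Q\subset Q_0$, call $Q$ an \emph{ancestor} of $R$, and say that $Q$ \emph{protects} $R$ if
$$M(E_Q\cap R)>r(R)^a/6 .$$
Then, among the cubes $k$ generations below $Q_0$, at most $5\cdot2^{ak}\,16^{\,l}$ have $l$ or fewer ancestors that do not protect them.
\end{lemma}

\begin{proof}
For each $Q$, fix a cover $\cU_Q$ of $E_Q$ by proper dyadic subcubes of $Q$ with $\sum_{U\in\cU_Q}r(U)^a\le r(Q)^a/4$. To a cube $R$ that is $k$ generations below $Q_0$, we associate a route from $Q_0$ to $R$. From the current cube $Q\ne R$, the route moves as follows.
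\begin{enumerate}
\item If $Q$ does not protect $R$, it moves to the child of $Q$ containing $R$.
\item If $Q$ protects $R$ and some $U\in\cU_Q$ contains $R$, it moves to such a $U$.
\item Otherwise, it moves directly to $R$.
\end{enumerate}
Give a move from $Q$ to $Q'$ the weight $(r(Q')/r(Q))^a$, with an extra factor $1/16$ if it is of type 1. The weight of a route is the product of the weights of its moves.

From a given $Q$, the possible moves of type 1 have total weight $2^{d-a}/16\le1/4$. Those of type 2 also have total weight at most $1/4$. If a move of type 3 leads to $R$, then the members of $\cU_Q$ inside $R$ cover $E_Q\cap R$, and so the sum of $r(U)^a$ over these members exceeds $r(R)^a/6$. The cubes $R$ are disjoint, so the moves of type 3 have total weight at most $3/2$.

A route consists of moves of types 1 and 2, followed by at most one move of type 3. The total weight of all routes is therefore at most $(1+3/2)\sum_{i\ge0}2^{-i}=5$. Each cube counted in the lemma has its own route, of weight at least $2^{-ak}16^{-l}$.
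\end{proof}

\begin{theorem}\label{tzero}
There is an $\alpha\in(a,\beta)$ such that $m(\alpha)=0$.
\end{theorem}

\begin{proof}
Realize the Brownian trace as in (F1). Let $\gamma:[0,1]\to\{\sigma\le|x|\le1-\sigma\}$ be an injective parametrization of a subarc of $\eta$, chosen as a function of $\eta$, that joins the two boundary spheres of this shell. Fix $k_0$ with $3\cdot2^{-k_0}<\sigma$. Let $K$ be large, and let $p=p(K)$ be given by Lemma \ref{lloop}.

\medskip\noindent\emph{The construction.}
We examine the dyadic cubes in $[-1,1)^d$ of generation at least $k_0$ one at a time, finishing each generation before starting the next. We maintain a closed set $F\subset[0,1]$ of times that have not been bypassed. Initially $F=[0,1]$.

Suppose that it is the turn of a cube $Q$ of side $r$. Call $Q$ \emph{active} if
$$M\bigl(\gamma(F)\cap Q\bigr)>r^a/6 .$$
If $Q$ is not active, set $E_Q:=\gamma(F)\cap Q$ and leave $F$ unchanged.

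Suppose that $Q$ is active. The function $t\mapsto M(\gamma(F\cap[0,t])\cap Q)$ vanishes at $0$. It is continuous, because its increment over $[t,t']$ is at most $C(\diam\gamma[t,t'])^a$. The same holds with time reversed. We can therefore choose times $u$ and $v$ such that the sets
$$
E^-:=\gamma(F\cap[0,u])\cap Q,\qquad E^+:=\gamma(F\cap[v,1])\cap Q
$$
satisfy $M(E^\pm)=r^a/12$. Since $Q$ is active, subadditivity forces $u<v$. Set $E_Q:=E^-\cup E^+$, and let $G$ be given by Lemma \ref{lloop}.

If $\cL\cap G$ is nonempty, pick one of its loops uniformly, and accept it with probability $p/(1-e^{-\mu(G)})$. If a loop is accepted, call it $\ell_Q$ and say that $Q$ \emph{succeeds}. The process $\cL\cap\Omega_Q$ is independent of $\eta$ and of everything examined earlier. Hence, given the past, an active cube succeeds with probability exactly $p$, and then $\ell_Q$ has law $\mu|_G/\mu(G)$.

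When $Q$ succeeds, $\ell_Q$ contains points $\gamma(u')$ and $\gamma(v')$ with $u',v'\in F$ and $u'\le u<v\le v'$. Delete the open interval $(u',v')$ from $F$. The loop $\ell_Q$ meets $\eta$, and it lies in $\U$ by the choice of $k_0$. It is therefore part of the trace.

In all cases $M(E_Q)\le r^a/6$. Moreover, if $Q$ is inactive or succeeds, then
\begin{equation}\label{eleft}
\gamma(F)\cap Q\subset E_Q\qquad\text{at all later stages.}
\end{equation}

\medskip\noindent\emph{The number of active cubes.}
Let $n_k$ be the expected number of active cubes of generation $k$, and let $R$ be a cube of that generation. Whether an ancestor $Q$ protects $R$ is decided before $\cL\cap\Omega_Q$ is examined. If $Q$ does not protect $R$ and \eqref{eleft} holds, then $R$ will not be active. So for $R$ to be active, every ancestor that does not protect it must be active and must fail. It follows that, for $l\ge0$,
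$$
\P\bigl[R\text{ is active and more than }l\text{ ancestors do not protect it}\bigm|\eta\bigr]\le(1-p)^l .
$$
Only cubes that meet $\gamma$ can be active, and by (F2) their expected number is at most $C2^{\beta k}$.

Put $b:=(\beta-a)/8$ and $l:=b(k-k_0)$. Apply Lemma \ref{lcount} within each cube of generation $k_0$. Since $a+4b=\beta-4b$, we obtain
$$
n_k\le C\,2^{\beta k}e^{-bpk}+C\,2^{(\beta-4b)k}.
$$
Nothing so far depends on $\alpha$. Now choose
$$\alpha:=\beta-bp/2\in(a,\beta).$$
Then
\begin{equation}\label{esum}
\sum_{k\ge k_0}n_k2^{-\alpha k}\le C\sum_{k\ge0}\bigl(e^{-bpk/2}+2^{-3bk}\bigr)\le C/p .
\end{equation}
Each active cube succeeds with probability $p$, so Lemma \ref{lloop}(iii) gives
\begin{equation}\label{ecost}
\E\sum_{Q\text{ succeeds}}\Delta(\ell_Q)\le\sum_{k\ge k_0}n_k\,p\,CK^{1-\alpha}2^{-\alpha k}m\le CK^{1-a}m .
\end{equation}

\medskip\noindent\emph{The part that is never bypassed.}
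Let $F_\infty$ be the intersection of the successive sets $F$. We show that almost surely
\begin{equation}\label{enull}
\cH^\alpha\bigl(\gamma(F_\infty)\bigr)=0 .
\end{equation}
By \eqref{esum}, the sum of $r(Q)^\alpha$ over all active cubes is almost surely finite. Hence the points lying in infinitely many active cubes form an $\cH^\alpha$-null set.

For $j\ge k_0$, let $N_j$ be the set of points of $\gamma(F_\infty)$ that lie in no active cube of generation at least $j$. A cube $Q$ of generation at least $j$ is either inactive or disjoint from $N_j$, and so $M(N_j\cap Q)\le r(Q)^a/6$. Let $Q'$ have generation $j$, and cover $N_j\cap Q'$ by dyadic subcubes $Q_i$ of $Q'$. Then
$$M(N_j\cap Q')\le\sum_iM(N_j\cap Q_i)\le\frac16\sum_ir(Q_i)^a .$$
Taking the infimum over covers gives $M(N_j\cap Q')\le M(N_j\cap Q')/6$. Thus $M(N_j)=0$. Since $\alpha>a$, also $\cH^\alpha(N_j)=0$, and \eqref{enull} follows.

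\medskip\noindent\emph{The crossing.}
The endpoints of a deleted interval belong to $F$ at the time of its deletion. Hence any two deleted intervals are disjoint or nested. Their lengths tend to $0$ with the generation, because $\gamma^{-1}$ is uniformly continuous. Each deleted interval therefore lies in a maximal one, and the maximal ones are the components of $[0,1]\setminus F_\infty$. Note that $0,1\in F_\infty$.

Let $\delta>0$. For each maximal interval $(u',v')$, with corresponding cube $Q$, choose a continuum $\Gamma_Q\subset\ell_Q$ containing $\gamma(u')$ and $\gamma(v')$. We can do this so that
$$\sum_Q\cH^\alpha(\Gamma_Q)\le\delta+\sum_Q\Delta(\ell_Q).$$
Let $\Gamma$ be the union of $\gamma(F_\infty)$ and these continua. It is compact, since each $\Gamma_Q$ meets $\gamma(F_\infty)$ and their diameters tend to $0$.

It is also connected. Suppose that it were the union of two disjoint nonempty closed sets, and label each $t\in F_\infty$ by the set containing $\gamma(t)$. Both labels occur. The two ends of a maximal interval have the same label, which we extend to the whole interval. Sufficiently close points of $F_\infty$ have the same label, so the extended labelling is locally constant on $[0,1]$. This is a contradiction.

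Thus $\Gamma$ is a continuum in the trace that contains $\gamma(0)$ and $\gamma(1)$. Letting $\delta\to0$ and using \eqref{ecost} and \eqref{enull}, we get $\E Y_\sigma\le CK^{1-a}m$. By Lemma \ref{lshell},
$$m(\alpha)\le CK^{1-a}\,m(\alpha).$$
Here $C$ depends on neither $K$ nor $\alpha$, and $m(\alpha)$ is finite. For $K$ large, this implies $m(\alpha)=0$.
\end{proof}

\section{Arcs and random walk paths}

Fix $\alpha$ as in Theorem \ref{tzero}, and fix $\theta\in(\alpha/2,\beta/2)$. Constants may now depend on these choices. We first restate Theorem \ref{tzero} in terms of time.

A \emph{chain} for a path $\omega$ on $[s,t]$ is a finite sequence of closed intervals $J_1,\dots,J_q\subset[s,t]$ such that $s\in J_1$, $t\in J_q$, and $\omega(J_i)\cap\omega(J_{i+1})\ne\emptyset$ for $i<q$. Its \emph{size} is $\sum_i|J_i|^\theta$.

\begin{lemma}\label{lchain}
Almost surely, for all $0\le s<t\le1$, there are chains for $B$ on $[s,t]$ of arbitrarily small size. Their members can be taken to be intersections of $[s,t]$ with closed dyadic subintervals of $[0,1]$.
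\end{lemma}

\begin{proof}
We use the covering estimate behind Kaufman's dimension doubling theorem \cite{Ka}. For a cube $Q$ of generation $k\ge1$, let $\mathcal J_Q$ be the family of closed dyadic intervals $J\subset[0,1]$ of length $4^{-k}$ such that $B(J)$ meets $Q$. From any starting point, Brownian motion meets $Q$ during the $j$-th time interval of this length with probability at most $C/j$. By the Markov property, $\E[(\#\mathcal J_Q)^q]\le C_qk^q$ for every integer $q\ge1$. The Borel--Cantelli lemma and the boundedness of $B[0,1]$ now give a finite random variable $\Xi$ such that, for all these cubes,
\begin{equation}\label{eKauf}
\sum_{J\in\mathcal J_Q}|J|^\theta\le\Xi\,r(Q)^\alpha .
\end{equation}

By Theorem \ref{tzero}, $\Delta[0,1]=0$ almost surely. So for all $s<t$ in $[0,1]$, the set $B[s,t]$ contains a continuum through $B_s$ and $B_t$ that is covered by finitely many dyadic cubes with $\sum r(Q)^\alpha$ as small as we please. The sets $B(J\cap[s,t])$, with $J\in\mathcal J_Q$ for one of these cubes, form a finite closed cover of the continuum. Among these intervals, one contains $s$ and one contains $t$. By connectedness we can extract a chain without repetitions, and \eqref{eKauf} bounds its size.
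\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tBM}]
By scaling, it suffices to consider times in $[0,1]$. Call an ordered pair of times a \emph{link}, and call the interval between them its \emph{span}. By Lemma \ref{lchain}, any link $(s,t)$ can be replaced by links $(s_1,t_1),\dots,(s_q,t_q)$ inside its span such that
$$s_1=s,\qquad t_q=t,\qquad B_{t_i}=B_{s_{i+1}}\quad(i<q),$$
and such that $\sum|t_i-s_i|^\theta$ is arbitrarily small.

Start from the given pair $(s,t)$ and repeat this replacement, so that at stage $n\ge1$ the sum over all links is at most $2^{-n}$. Assign the parameter interval $[0,1]$ to the first link. Whenever a link is replaced, divide its parameter interval, in order, among the new links. Let $f_n$ be the curve that follows $B$ along each link of stage $n$ during the parameter interval of that link.

If a link of stage $n$ has span $J$, then all later curves map its parameter interval into $B(J)$. Hence $f_n$ converges uniformly to a curve in $B[s,t]$ from $B_s$ to $B_t$. For every $n$, this curve is covered by the sets $B(J)$ of stage $n$. Since $B$ is H\"older continuous of every order below $1/2$, the curve has dimension at most $2\theta<\beta$. Finally, a curve with distinct endpoints contains an arc with the same endpoints.
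\end{proof}

Let $S$ be simple random walk on $\Z^d$. From now on $n$ is a power of $2$, and $nJ$ denotes the set of integers $i$ with $i/n\in J$. To transfer chains to $S$, we need to know that pieces of the walk which come close to each other are likely to meet. Estimates of this kind are known (see \cite{Lrw}); we prove the version that we need.

\begin{lemma}\label{lnear}
If $J$ and $J'$ are disjoint closed dyadic intervals in $[0,1]$, then
$$
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \P\bigl[\,0<\dist\bigl(S(nJ),S(nJ')\bigr)\le\delta\sqrt n\,\bigr]=0 .
$$
\end{lemma}

\begin{proof}
Assume that $J$ precedes $J'$. Let $L:=\lfloor\frac12\log_2(1/\delta)\rfloor$ and $t_l:=4^l\lceil\delta^2n\rceil$ for $0\le l\le L$, and put $t_{-1}:=0$. For large $n$ we have $t_L\le2\delta n$. Let $g_l(x):=\sum_{i\le t_l}\P[S_i-S_0=x]$. For a simple random walk $X$ and a constant $\Lambda\ge1$, call $l\in\{1,\dots,L\}$ \emph{good} if
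$$
\max_{i\le t_l}|X_i-X_0|\le\Lambda\sqrt{t_l}
\qquad\text{and}\qquad
\sum_{t_{l-1}\le i,j\le t_l}g_l(X_i-X_j)\le\Lambda\,t_l^{\,3-d/2}.
$$

The double sums are independent for different $l$ and have mean at most $Ct_l^{3-d/2}$. So the second condition fails for $L/8$ or more values of $l$ with probability at most $2^L(C/\Lambda)^{L/8}$. For the first condition, let
$$V_l:=t_l^{-1/2}\max_{t_{l-1}\le i\le t_l}|X_i-X_{t_{l-1}}|,\qquad 0\le l\le L .$$
These variables are independent, $\E e^{V_l}\le C$, and
$$\sum_{l=1}^Lt_l^{-1/2}\max_{i\le t_l}|X_i-X_0|\le2\sum_{l=0}^LV_l .$$
So the first condition fails for $L/8$ or more values with probability at most $C^{L+1}e^{-\Lambda L/16}$. We can therefore fix $\Lambda$ such that, with probability at least $1-C\delta^3$, at least $3L/4$ values of $l$ are good.

Cover the first half of $nJ$ by $O(\delta^{-2})$ intervals $[i,i+t_0]$, and attach to each the forward walk $X_j=S_{i+j}$, $j\le t_L$. Cover the second half in the same way, using backward walks. For small $\delta$, all these walks use only times in $nJ$. With probability $1-O(\delta)$, each has at least $3L/4$ good values. We work on this event.

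Let $T$ be the first time in $nJ'$ at which $S$ is within distance $\delta\sqrt n$ of $S(nJ)$. The position of $B$ at the right end of $J'$ is almost surely not in $B(J)$. By Donsker's theorem, the event that $T$ exists and $T+t_L\notin nJ'$ is therefore negligible in the double limit.

Suppose that $T$ exists and $T+t_L\in nJ'$, and condition on the walk up to time $T$. Put $X'_j:=S_{T+j}$, and choose one of the walks $X$ above such that $X[0,t_0]$ is within distance $\delta\sqrt n$ of $X'_0$. Call $l$ \emph{usable} if it is good for $X$ and $|X'_{t_{l-1}}-X'_0|\le\Lambda\sqrt{t_l}$. With probability at least $1-C\delta^3$, at least $L/2$ values are usable.

Condition also on $X'$ up to time $t_{l-1}$, and suppose that $l$ is usable. Count the pairs $(i,j)$ with
$$t_{l-1}\le i\le t_l,\qquad 2t_{l-1}\le j\le t_l,\qquad X_i=X'_j .$$
By the local central limit theorem, this count has mean at least $c\,t_l^{2-d/2}$. By the second condition in the definition of good, its second moment is at most $C\,t_l^{1-d/2}\,t_l^{3-d/2}$. So it is positive with probability at least some $c'>0$. Hence the probability that at least $L/2$ values are usable and $X'[0,t_L]$ misses $X[0,t_L]$ is at most $(1-c')^{L/2}$. This tends to $0$ with $\delta$.
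\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tRW}]
For an interval $I$ of integers, let $D(I)$ be the maximum, over $i\le j$ in $I$, of the distance from $S_i$ to $S_j$ in the graph traced by $S[i,j]$. Write $D_n:=D([0,n])$, so that $\diam\mathcal G_n\le D_n$. The functional $D$ is subadditive and increases by at most one at each step. As in Lemma \ref{lL2},
$$\P[D_n\ge i+j]\le\P[D_n\ge i]\,\P[D_n\ge j]$$
for positive integers $i,j$. Since $D_n\ge1$, it follows that $\|D_n\|_q\le C_q\,\E D_n$ for every $q\ge1$.

Fix $\theta'\in(\theta,\beta/2)$. For $n=2^N$, put
$$
A_N:=\max_{0\le k\le N}2^{-\theta'k}\,\E D_{2^k},\qquad W_n:=\max_J\,|J|^{-\theta}D(nJ),
$$
where $J$ ranges over the closed dyadic subintervals of $[0,1]$ of length at least $1/n$. Take $q\ge2$ with $q(\theta'-\theta)>1$. Summing over $J$ gives
\begin{equation}\label{eW}
\|W_n\|_q\le C\,A_N\,n^{\theta'}\Bigl(\sum_{k\ge0}2^k\,2^{-kq(\theta'-\theta)}\Bigr)^{1/q}\le C\,A_N\,n^{\theta'} .
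\end{equation}

Clearly $D_n\le W_n$. We claim that $D_n/W_n\to0$ in probability. Couple the rescaled walks with $B$ so that they converge uniformly on $[0,1]$. Let $I$ be a fixed closed dyadic interval, and let $\delta>0$. By Lemma \ref{lchain}, there is a deterministic finite family of dyadic intervals which, with probability at least $1-\delta$, contains a chain for $B$ on $I$ of size less than $\delta$. (A member that is reduced to an endpoint of $I$ can be replaced by a short dyadic subinterval of $I$.)

If two members $J,J'$ of this family intersect, then $nJ$ and $nJ'$ intersect for large $n$. If they are disjoint, then by Lemma \ref{lnear} the probability that $B(J)$ meets $B(J')$ while $S(nJ)$ misses $S(nJ')$ tends to $0$. Thus, with probability at least $1-\delta-o(1)$, the chain is also a chain for the walk. In that case the endpoints of $S(nI)$ are at distance at most $\delta W_n$ in the graph traced by $S(nI)$.

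Apply this to the $2^k$ dyadic intervals of length $2^{-k}$. Every subinterval of $[0,1]$ is a union of some of these and of parts of at most two others. Hence
$$D_n/W_n\le2\cdot2^{-k\theta}+o(1)$$
in probability. Since $k$ is arbitrary, the claim follows.

By the claim, \eqref{eW} and the Cauchy--Schwarz inequality,
$$
\E D_n\le\|D_n/W_n\|_2\,\|W_n\|_2=o(1)\,A_N\,n^{\theta'} .
$$
So for all large $N$, the maximum defining $A_N$ is not attained at $k=N$, and $A_N=A_{N-1}$. The sequence $A_N$ is therefore bounded. This gives $\E D_n\le Cn^{\theta'}$ for powers of $2$, and then for all $n$ by monotonicity. Since $\theta'<\beta/2$, the theorem follows.
\end{proof}

\end{document}
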